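\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{K\"ahler-Einstein metrics on Fano threefolds of genus twelve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Fano threefold of Picard rank one and genus twelve is K-semistable, and that it admits a K\"ahler-Einstein metric exactly when the net of skew forms defining it is GIT polystable. It follows that Donaldson's conjecture on cone angles holds for all of these manifolds. The proof expresses the CM line bundle through the boundary divisors of the moduli space, by computing the Futaki invariants of three nodal threefolds.
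\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a Fano manifold and let $D\in|-K_M|$ be smooth. In Donaldson's approach~\cite{Don12} to the K\"ahler-Einstein problem one solves
\begin{equation}\label{eq:cone}
\mathrm{Ric}(\omega)=\beta\omega+(1-\beta)[D]
\end{equation}
with cone angle $2\pi\beta$ along $D$, and lets $\beta$ increase. He conjectured that the supremum $R(M,D)$ of the possible $\beta\leqslant1$ is the greatest Ricci lower bound $R(M)$. Sz\'ekelyhidi~\cite{Sz12} disproved this on two K-unstable del Pezzo surfaces, for which the optimal angles were later found by Jeong-Park~\cite{JP}. On the other hand the conjecture is true if $M$ is K-semistable. For a given $M$ the basic questions are therefore whether it is K-semistable, and whether the metrics converge on $M$ itself as $\beta\to1$.

In this paper we answer these questions for the family containing Tian's examples~\cite{Tian97} of Fano manifolds with neither holomorphic vector fields nor K\"ahler-Einstein metrics. These are the threefolds $V_{22}$, that is, the smooth Fano threefolds of Picard rank one with $(-K)^3=22$. Let $W=\CC^7$, and let $G=\mathrm{Gr}(3,\Lambda^2W^*)$ be the space of nets of skew forms on $W$. By Mukai~\cite{Muk}, every $V_{22}$ has the form
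\[ M_N=\{U\in\mathrm{Gr}(3,W)\,:\,\sigma|_U=0\text{ for all }\sigma\in N\} \]
for a net $N\in G$, which is unique up to the action of $SL(W)$.

\begin{thm}\label{thm:main}
Let $M=M_N$ be any smooth Fano threefold of Picard rank one and degree $22$.
\begin{enumerate}
\item $M$ is K-semistable, and every special test-configuration for $M$ with zero Futaki invariant has smooth central fiber.
\item $M$ admits a K\"ahler-Einstein metric if and only if $N$ is polystable for the action of $SL(W)$ on $G$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:cone}
For every such $M$ and every smooth $D\in|-K_M|$, Equation~\eqref{eq:cone} has a solution for all $\beta\in(0,1)$. In particular $R(M,D)=R(M)=1$.
\end{cor}

Donaldson~\cite{Don08} showed that the Mukai-Umemura threefold, the $V_{22}$ with automorphism group $PGL_2$, is K\"ahler-Einstein. He proposed that existence in this family is governed by GIT, and Theorem~\ref{thm:main} confirms this. It was known for small deformations of a K\"ahler-Einstein member \cite{Sz10}, and for the members with a $\CC^*$-action, by Cheltsov-Shramov~\cite{CS} and Fujita~\cite{Fuj}; see also \cite{ACC}. Xu-Zhuang~\cite{XZ} pose the problem of showing that every Fano threefold of Picard rank one is K-semistable. As they explain, the work of Abban-Zhuang~\cite{AZ} leaves two families, of genus $10$ and $12$, and the second is especially subtle because it has strictly semistable members. We settle the second family, and do not consider the first.

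Our proof makes no estimates on $M$. It relies instead on the recent theorem of Kaloghiros-Liu-Petracci-Zhao~\cite{KLPZ}, that the singular K-semistable degenerations of $V_{22}$ form four divisors $\Sigma_1,\ldots,\Sigma_4$, whose general members have one node. That theorem does not say which smooth threefolds are K-semistable. We obtain this from the following formula.

\begin{thm}\label{thm:CM}
On the normalization of the K-moduli stack of $V_{22}$, the CM line bundle $\lambda$ satisfies
\[ \lambda\sim_\QQ15\Sigma_1+5\Sigma_2+10\Sigma_3+9\Sigma_4, \]
and moreover $2\Sigma_1+\Sigma_3\sim_\QQ\Sigma_2+5\Sigma_4$.
\end{thm}

The first relation is given by a section $\Delta$ of $\lambda$ which is defined and non-zero at \emph{every} smooth $V_{22}$, semistable or not. Since the coefficients are positive, $\Delta$ has no poles on the K-moduli stack. We deduce that it has no pole along any special test-configuration, and its order of vanishing there is a positive multiple of the Futaki invariant. The use of the compactness of K-moduli to study explicit examples goes back to Mabuchi-Mukai~\cite{MM} and Odaka-Spotti-Sun~\cite{OSS}. Here we only need to understand the moduli space in codimension one.

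The section is constructed in Section~\ref{sec:nets}. Its orders of vanishing are computed in Section~\ref{sec:nodal}, and the results above are proved in Section~\ref{sec:proof}. Section~\ref{sec:further} contains some further consequences. Our sign convention, opposite to that of \cite{Sz12}, is that K-semistability means $\Fut\geqslant0$.

\section{Nets of skew forms}\label{sec:nets}
Let $G^\circ\subset G$ be the open set of nets for which $M_N$ is a smooth threefold. We use Mukai's theorem in the following form (see \cite{Muk}, and Bayer-Kuznetsov-Macr\`\i~\cite{BKM1,BKM2} for complete proofs). The $M_N$ with $N\in G^\circ$ are exactly the threefolds $V_{22}$. The restriction $\mathcal U$ of the tautological bundle is the unique exceptional bundle with its rank and Chern classes, and it recovers $W^*=H^0(\mathcal U^*)$ and $N=\ker(\Lambda^2W^*\to H^0(\Lambda^2\mathcal U^*))$. An exceptional bundle extends \'etale locally over any family, so the moduli stack of $V_{22}$ is
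\[ \cV=[G^\circ/PGL(W)]. \]

There are two natural invariants of a net. The forms of rank at most $4$ make up an irreducible variety of codimension $3$ and degree $14$ in $\PP(\Lambda^2W^*)$. Let $\mathrm{Ch}\in H^0(G,\cO(14))$ be its Chow form. Next, fix a basis $\sigma_1,\sigma_2,\sigma_3$ of $N$, view the $\sigma_i$ as maps $W\to W^*$, and consider
\[ \Phi_N:W^3\to(W^*)^3,\qquad\Phi_N(v_1,v_2,v_3)=(\sigma_iv_j-\sigma_jv_i)_{i<j}. \]
Invariantly this is a map $\Hom(N,W)\to\Hom(\Lambda^2N,W^*)$. Its determinant has degree $21$ in the $\sigma_i$, so it defines a section $\det\Phi\in H^0(G,\cO(7))$.

\begin{prop}\label{prop:nets}
We have $G^\circ=\{\mathrm{Ch}\cdot\det\Phi\neq0\}$. In particular $G^\circ$ is affine, and all of its points are GIT semistable.
\end{prop}
\begin{proof}
The differential of the equations of $M_N$ at a point $U$ is a map
\[ \Hom(U,W/U)\to\Hom(N,\Lambda^2U^*), \]
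and $N\notin G^\circ$ if and only if at some $U\in M_N$ its image is annihilated by a non-zero tensor in $N\otimes\Lambda^2U$. In suitable bases $\sigma_i$ of $N$ and $v_i$ of $U$, a tensor of rank $r$ is $\sum_{i\leqslant r}\sigma_i\otimes v_{i+1}\wedge v_{i+2}$, with indices modulo $3$. It annihilates the image exactly when
\begin{equation}\label{eq:sing}
\epsilon_i\sigma_iv_j=\epsilon_j\sigma_jv_i\quad\text{for all }i\neq j,
\end{equation}
where $\epsilon_i=1$ for $i\leqslant r$ and $\epsilon_i=0$ otherwise. If $r=3$ this says $\Phi_N(v_1,v_2,v_3)=0$. If $r=2$ it implies $\Phi_N(0,0,v_3)=0$. If $r=1$ it says that $\sigma_1$ kills $v_2$ and $v_3$, so $\sigma_1$ has rank at most $4$. Thus $\mathrm{Ch}\cdot\det\Phi$ vanishes outside $G^\circ$.

Conversely, suppose that $\sigma_1$ has rank at most $4$, so that its kernel contains a three-dimensional space. This space contains a plane $\langle v_2,v_3\rangle$ isotropic for $\sigma_2$ and $\sigma_3$. The common orthogonal of the plane has dimension at least $7-4=3$, so the plane lies in some $U\in M_N$. Then \eqref{eq:sing} holds with $r=1$, and $N\notin G^\circ$.

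Now suppose that $\Phi_N(v_1,v_2,v_3)=0$, with the $v_i$ not all zero. If they are independent, then $\sigma_i(v_j,v_k)$ is symmetric in $i,j$ and skew in $j,k$, so it vanishes. The $v_i$ then span a point of $M_N$ satisfying \eqref{eq:sing} with $r=3$. If they span a plane, we can change basis so that $v_3=0$, and then $\sigma_3$ has rank at most $4$. If they span a line, then a pencil in $N$ has a common kernel vector. This last possibility occurs in codimension at least $12-2-6=4$ in $G$. So $\{\det\Phi=0\}$ has a dense subset disjoint from $G^\circ$, and since $G^\circ$ is open the whole set is disjoint from $G^\circ$.
\end{proof}

For a family $\pi:\cX\to B$ of klt Fano threefolds, the CM line bundle $\lambda$ is the $\QQ$-line bundle with class $-\pi_*(K_{\cX/B}^4)$. It is defined as the leading term of the Knudsen-Mumford expansion
\begin{equation}\label{eq:KM}
\det\pi_*\cO(-mK_{\cX/B})=-\frac{m^4}{24}\,\lambda+O(m^3),
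\end{equation}
for divisible $m$. By a section of $\lambda$ we mean a section of a positive power of it, and we divide orders of vanishing by that power. We can then also multiply sections by rational powers of functions.

\begin{cor}\label{cor:section}
On $\cV$ there is a nowhere vanishing section $\Delta_0$ of $\lambda$, and a non-constant nowhere vanishing function $u$.
\end{cor}
\begin{proof}
Since $\mathrm{Pic}(G)=\ZZ$ and we have removed a divisor, $\mathrm{Pic}(G^\circ)$ is finite. So a power of $\lambda$ has a nowhere vanishing section on $G^\circ$. This section is invariant, because every invertible regular function on $PGL(W)$ is constant. For the function take $u=(\det\Phi)^2/\mathrm{Ch}$, which is non-constant since $\mathrm{Ch}$ is irreducible.
\end{proof}

\section{Nodal degenerations}\label{sec:nodal}
The stack of $\QQ$-Gorenstein families of klt Fano threefolds is algebraic and locally of finite type, with affine diagonal \cite{BHLLX}. It contains $\cV$ as a smooth irreducible open substack. Let $\cF$ be the normalization of the closure of $\cV$, and let $\cF^{ss}\subset\cF$ be the K-semistable locus. This locus is open and has a proper good moduli space \cite{LXZ,Xu}, and it is non-empty by \cite{Don08}.

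We will say that $X$ is a \emph{nodal $V_{22}$} if it is a Fano threefold of Picard rank one and degree $22$ whose singularities are ordinary double points. We write $h=-K_X$. By Namikawa~\cite{Nam} the deformations of $X$ are unobstructed, and the nodes can be smoothed independently. By Jahnke-Radloff~\cite{JR} the smoothing has Picard rank one. So $X$ is a smooth point of $\cF$, near which $\cF\setminus\cV$ is a normal crossing divisor with one branch for each node $p$. The normal line to this branch is the local deformation space $T^1_p$.

We need the following two results.

\begin{thm}[Prokhorov~\cite{Pro}; see also \cite{KP}]\label{thm:Pro}
The nodal $V_{22}$ with exactly one node form four irreducible families. In the $i$-th family, one of the two small resolutions is
\begin{enumerate}
\item the blowup of $\PP^3$ along a smooth rational quintic curve;
\item the blowup of a smooth quadric threefold along a smooth rational quintic curve;
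\item the blowup of the quintic del Pezzo threefold along a smooth rational quartic curve;
\item $\PP(\mathcal E)\to\PP^2$, for a stable rank two bundle with $c_1=0$, $c_2=4$.
\end{enumerate}
\end{thm}

Let $\Sigma_i\subset\cF$ be the closure of the $i$-th family.

\begin{thm}[Kaloghiros-Liu-Petracci-Zhao~\cite{KLPZ}]\label{thm:KLPZ}
In the K-moduli stack of $V_{22}$, the locus of singular members is purely divisorial, and it has four irreducible components, which correspond to the families in Theorem~\ref{thm:Pro}.
\end{thm}

Since normalization is a finite map, every prime divisor of $\cF^{ss}$ in the complement of $\cV$ is therefore one of the $\Sigma_i$. This is the only way in which we use Theorem~\ref{thm:KLPZ}. The goal of this section is the following.

\begin{prop}\label{prop:orders}
Let $\Delta$ be a nowhere vanishing section of $\lambda$ over $\cV$, and let $a_i$ be its order along $\Sigma_i$. Then
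\begin{equation}\label{eq:system}
4a_3-2a_1=10,\qquad a_2+a_3=15,\qquad 5a_2-a_4=16.
\end{equation}
\end{prop}

Each equation comes from a nodal $V_{22}$ with a $\CC^*$-action. We start with three lemmas for working with such threefolds.

We say that a node has \emph{type $i$} if its branch lies in $\Sigma_i$. For a Weil divisor $B$ on $X$, set
\[ d(B)=(h^2\cdot B)^2-22\,(h\cdot B^2). \]
This can be computed using any lift of $B$ to a resolution, and it is unchanged if we add a multiple of $h$ to $B$.

\begin{lem}\label{lem:type}
Let $(d_1,d_2,d_3,d_4)=(33,37,36,25)$. If $B$ is Cartier away from the node $p$, and $d(B)=d_i$, then $p$ has type $i$.
\end{lem}
\begin{proof}
In the four cases of Theorem~\ref{thm:Pro}, the pullback $H$ of the hyperplane class has
\[ (h^2\cdot H,\;h\cdot H^2)=(11,4),\quad(13,6),\quad(16,10),\quad(12,2). \]
In the first three cases $H$ generates $\mathrm{Cl}/\ZZ h\cong\ZZ$. In the last, $h=2\xi+3H$ for the tautological class $\xi$, so $H$ is twice a generator. It follows that in the $j$-th family $d$ only takes the values $k^2d_j$, with $k\in\ZZ$.

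Now deform $X$ along the branch of $p$, and blow up the persisting node in this family. The class $B$ lifts to a line bundle on $\mathrm{Bl}_pX$, which extends to the nearby fibers since $H^2(\cO)=0$. So if $p$ has type $j$, then $d_i=k^2d_j$ for an integer $k$. This forces $i=j$.
\end{proof}

Suppose that $\CC^*$ acts on a smooth or nodal threefold $Y$. Let $c$ be the equivariant first Chern class of $-K_Y$, and set
\[ I(Y)=\int_Yc^4. \]
We identify $H^2_{\CC^*}(\mathrm{pt})$ with $\ZZ$, in such a way that at a smooth fixed point $x$ the value $c(x)$ is the sum of the tangent weights. Up to a constant factor $I(Y)$ is the Futaki invariant. It is unchanged by small resolutions, and it vanishes if the action comes from a semisimple group acting on $Y$.

\begin{lem}\label{lem:weight}
If $\CC^*$ acts on a nodal $V_{22}$ denoted $X$, then
\[ -I(X)=\sum_{p}a_{\mathrm{type}(p)}\,c(p), \]
where the sum is over the nodes.
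\end{lem}
\begin{proof}
On the open substack of $\cF$ where the threefolds are smooth or nodal, $\Delta$ gives an isomorphism of $\QQ$-line bundles $\lambda\cong\cO(\sum a_i\Sigma_i)$. We compare the weights on the fibers over $X$. The weight of $\lambda$ is $-I(X)$. The fiber of $\cO(\Sigma_i)$ is the tensor product of the $T^1_p$ over the nodes of type $i$.

Embed a neighborhood of $p$ equivariantly in $\CC^4$. Then $T^1_p$ is the fiber at $p$ of the normal bundle; let $s$ be its weight. The Hessian of the equation is non-degenerate, so the weights of $\CC^4$ add up to $2s$. By adjunction $c(p)=2s-s=s$.
\end{proof}

\begin{lem}\label{lem:blowup}
Let $Y$ be a smooth projective threefold with a $\CC^*$-action.
\begin{enumerate}
\item If $C\subset Y$ is a smooth invariant curve, whose normal bundle has equivariant Chern classes $n_1,n_2$, then
\[ I(\mathrm{Bl}_CY)-I(Y)=\int_C(-6c^2+4cn_1-n_1^2+n_2). \]
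This is zero if $C$ is an orbit closure, and the weights of $Y$ at its two ends are the negatives of each other.
\item Let $S\cong\PP^1\times\PP^1$ be an invariant divisor with normal bundle $\cO(-1,-1)$, so that the equivariant class $(c+S)|_S$ is a constant $s$. Then
\[ \int_Y(c+S)^4=I(Y)+5s. \]
\end{enumerate}
\end{lem}
\begin{proof}
For (1) we expand $(c-E)^4$, where $E$ is the exceptional divisor. The classes $E,E^2,E^3,E^4$ push forward to $0$, $-[C]$, $-n_1[C]$, $-(n_1^2-n_2)[C]$, which gives the formula. In the special case the integrand takes the same value at both ends, so the integral vanishes by localization.

For (2) let $e=S|_S$, so that $\int_Se^2=2$. The equivariant first Chern class of $S$ is $s-2e$, and its cube has integral zero since $\mathrm{Aut}^0(S)$ is semisimple. Hence $\int_Se^3=3s$. Writing $c=(c+S)-S$ we get
\[ I(Y)-\int_Y(c+S)^4=\int_S(-4s^3+6s^2e-4se^2+e^3)=-5s.\qedhere \]
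\end{proof}

We will use the following standard facts repeatedly. Blowing up a smooth rational curve $C$ lowers $(-K)^3$ by $2(-K\cdot C)+2$. If another smooth curve $\ell$ meets $C$ at one point, with a different tangent direction, then the normal bundle of its strict transform is the sheaf of normal vector fields along $\ell$ whose value at that point lies in the direction of $C$. A smooth rational curve with normal bundle $\cO(-1)^2$ will be called a $(-1,-1)$-curve. Contracting one produces a node.

\begin{proof}[Proof of Proposition~\ref{prop:orders}]
The first two examples have the same structure. We start with a threefold $P$ with a $\CC^*$-action whose fixed locus consists of two lines $\ell,\ell'$. The normal weights are $b_1,b_2>0$ along $\ell$, and $-b_1,-b_2$ along $\ell'$. We choose disjoint orbit closures $C_1,\ldots,C_k$ joining $\ell$ to $\ell'$, and write $w_i\in\{b_1,b_2\}$ for the tangent weight of $C_i$ at $\ell$. Let $s=b_1+b_2$.

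\smallskip
\noindent\emph{First example.} Here $P=\PP^3$ with weights $(0,0,1,1)$, so $b_1=b_2=1$. The $C_i$ are four general lines meeting $\ell$ and $\ell'$, and $w_i=1$.

\smallskip
\noindent\emph{Second example.} Here $P=\{x_0y_0+x_1y_1+z^2=0\}\subset\PP^4$, where the $x_j$, $z$, $y_j$ have weights $0,1,2$ respectively. The normal bundle of $\ell$ is $\cO(1)\oplus\cO$, with weights $1$ and $2$. We take $C_1$ to be an invariant conic, with $w_1=1$, and $C_2,C_3$ to be invariant lines, with $w_2=w_3=2$.

\smallskip
Let $P_1$ be the blowup of $P$ along the $C_i$, with exceptional divisors $E_i$. In $P_1$ both $\ell$ and $\ell'$ become $(-1,-1)$-curves. Indeed, in the first example the normal bundle $\cO(1)^2$ undergoes four general modifications, so it has degree $-2$ and no sections. In the second, the two lines each lower the degree of the summand $\cO(1)$ by one, and the conic does the same for $\cO$.

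Let $Y$ be the blowup of $P_1$ along $\ell$, with exceptional divisor $S$. We have
\[ (-K_Y)^3=64-4\cdot10-2=22,\qquad(-K_Y)^3=54-14-2\cdot8-2=22 \]
in the two cases. Let $f_i,f_i'\subset Y$ be the strict transforms of the fibers of $E_i$ over $C_i\cap\ell$ and $C_i\cap\ell'$. In $P_1$ these fibers have normal bundle $\cO\oplus\cO(-1)$, with $\cO$ tangent to $E_i$. Since $\ell$ is transverse to $E_i$, the curve $f_i$ is a $(-1,-1)$-curve. Also $-K_Y\cdot f_i'=1$.

We claim that $-K_Y$ is nef, and has degree zero only on $f_1,\ldots,f_k$ and $\ell'$. Every curve degenerates to a sum of invariant curves, so we first consider those. Outside $S$ and $\ell'$ the only fixed points are $q_i\in f_i$ and $q_i'\in f_i'$. The weights at $q_i$ are $w_i$, $s-w_i$, $w_i-s$, and those at $q_i'$ are their negatives. Thus
\[ c(q_i)=w_i,\qquad c(q_i')=-w_i,\qquad c|_{\ell'}=-s, \]
while $c$ equals $b_1$ or $b_2$ at the fixed points in $S$.

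On the closure of an orbit running from $x$ to $y$ as $t$ goes from $0$ to $\infty$, the degree of $-K_Y$ has the sign of $c(x)-c(y)$. There is only one negative weight at $q_i$, so the only orbit ending there is the one in $f_i$. Similarly the only orbit starting at $q_i'$ is the one in $f_i'$. An orbit ending in $S$ lies in $S$, where $-K_Y$ is ample, and no orbit starts on $\ell'$. Every remaining orbit runs from a point with $c>0$ to a point with $c<0$. This proves the claim for invariant curves, and shows that $-K_Y$ is nef. Finally, any other curve of degree zero would degenerate into one of the disjoint $(-1,-1)$-curves $f_i,\ell'$. This is impossible, since such a curve has a neighborhood containing no other compact curve.

By the base point free theorem, $-K_Y$ contracts these $k+1$ curves to the nodes of a Fano threefold $X$ of degree $22$. Let $H$ be the hyperplane class of $P$ and $B_i=H-E_i$. Then
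\[ B_i\cdot f_j=\delta_{ij},\qquad B_i\cdot\ell'=0,\qquad H\cdot f_j=0,\qquad H\cdot\ell'=1. \]
Since $Y$ has Picard rank $k+2$, it follows that $X$ has Picard rank one. It also follows that each of $B_i$ and $H$ is Cartier on $X$ away from a single node, so Lemma~\ref{lem:type} applies to them.

The blown up curves have total degree $5$, so $(h^2\cdot H,h\cdot H^2)$ is $(11,4)$ in the first example and $(13,6)$ in the second. The node coming from $\ell'$ thus has type $1$ and type $2$ respectively.

A general member of $|B_i|$ is the strict transform of a hyperplane section containing $C_i$. It is disjoint from $S$, and $h|_{B_i}=-K_{B_i}+B_i|_{B_i}$. For a line in $\PP^3$ it is a plane blown up in three points, and for the conic it is a quadric blown up in two points. In both cases $B_i|_{B_i}=0$, so $(h^2\cdot B_i,h\cdot B_i^2)=(6,0)$, and the node has type $3$. For a line in the quadric, $B_i$ is a quadric surface blown up in three points, and $B_i|_{B_i}$ is the class of a ruling. We get $(9,2)$, so $d(B_i)=37$ and the node has type $2$.

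We have $I(P)=0$, and then $I(P_1)=0$ by Lemma~\ref{lem:blowup}(1). On $Y$ the class $c+S$ is pulled back from $P_1$, and restricts to $s$ on $S$. So $I(X)=I(Y)=-5s$ by Lemma~\ref{lem:blowup}(2). Lemma~\ref{lem:weight} now gives
\[ 10=4a_3-2a_1,\qquad15=a_3+2a_2+2a_2-3a_2. \]
These are the first two equations in \eqref{eq:system}.

\smallskip
\noindent\emph{Third example.} Let $\CC^*$ act on $\PP^1\times\PP^2$, with weights $(0,4)$ on the coordinates $x_0,x_1$ and $(0,1,2)$ on $y_0,y_1,y_2$. Let $H_1,H_2$ be the two hyperplane classes, and $q=y_0y_2-y_1^2$. The curve
\[ \Gamma=\{q=0,\ x_1y_0^2=x_0y_2^2\} \]
is the closure of the orbit $([1:t^4],[1:t:t^2])$. It is smooth, and at its ends the tangent weights of $\PP^1\times\PP^2$ are $\pm(4,1,2)$. Let $P_1$ be the blowup along $\Gamma$, with exceptional divisor $E$. Then $I(P_1)=0$ and $(-K_{P_1})^3=54-30=24$. The class $B=H_1+2H_2-E$ defines a morphism
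\[ z=[x_0q:x_1q:x_1y_0^2-x_0y_2^2]:P_1\to\PP^2. \]
This embeds $P_1$ in $\PP^1\times\PP^2\times\PP^2$, with $-K_{P_1}=H_1+H_2+B$.

Write $y_*=[1:0:0]$ and $z_*=[0:0:1]$. The fiber $S=\{z=z_*\}$ is the strict transform of $\PP^1\times\{q=0\}$, and it contains the curve $m=\PP^1\times\{(y_*,z_*)\}$. Let $Y$ be the blowup of $P_1$ along $m$, with exceptional divisor $E_m$. We have $(-K_Y)^3=20$. The normal bundle of $S$ is $\cO(-1,0)$ in $P_1$, and it becomes $\cO(-1,-1)$ in $Y$. Let $f$ be the strict transform of the fiber of $E$ over $([1:0],y_*)$. The curve $m$ meets this fiber and is transverse to $E$, so as before $f$ is a $(-1,-1)$-curve. It is disjoint from $S$, since $S\cdot f$ drops from $1$ to $0$ under the blowup.

We have $-K_Y=H_1+(H_2+B-E_m)$, and both terms are base point free. The second one gives the projection of the Segre variety $\PP^2\times\PP^2$ from the point $(y_*,z_*)$. So $-K_Y$ is nef, and on a curve of degree zero $x$ is constant while $(y,z)$ moves along a line through this point. On such a line either $z=z_*$ or $y=y_*$. The first case is impossible, because $z=z_*$ implies that $y$ lies on a smooth conic. In the second case the curve is $f$.

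Now $h=-K_Y+S$ is trivial on $S$, and it is at least $-K_Y$ on all curves not contained in $S$. So $h$ is nef, $h^3=22$, and $h$ contracts exactly $S$ and $f$, to the two nodes of a Fano threefold $X$. The degrees of $(H_1,H_2,B)$ on the two rulings of $S$ and on $f$ are
\[ (1,0,0),\qquad(0,2,0),\qquad(0,0,1). \]
Since $Y$ has Picard rank $4$, the Picard rank of $X$ is one.

The class $H_1$ is Cartier away from the image of $S$. Its general member is a plane blown up in five points, which meets $S$ in a $(-1)$-curve. So $(h^2\cdot H_1,h\cdot H_1^2)=(5,0)$, and this node has type $4$. The class $B$ is Cartier away from the image of $f$. Its general member is disjoint from $S$, and is the total space of a pencil of plane conics, with $B|_B$ the class of a fiber. So $(h^2\cdot B,h\cdot B^2)=(9,2)$, and this node has type $2$.

It remains to compute the weights. At $x=[1:0]$ the curve $m\subset P_1$ has tangent weight $4$ and normal weights $1,-2$. At $x=[0:1]$ it has tangent weight $-4$ and normal weights $1,2$. The triple $(c,n_1,n_2)$ is thus $(3,-1,-2)$ and $(-1,3,2)$ at these points. By Lemma~\ref{lem:blowup}(1) and localization,
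\[ I(Y)=\frac{-69}{4}+\frac{-25}{-4}=-11. \]
At the fixed point of $S\subset Y$ over $([0:1],y_*)$, the weights tangent to $S$ are $-4,1$ and the normal weight is $2-1=1$. So $(c+S)|_S=-2+1=-1$. This is the value of $c$ at the node of type $4$, and Lemma~\ref{lem:blowup}(2) gives $I(X)=-16$. At the fixed point of $f$ away from $E_m$ the weights are $1,2,2$, so $c=5$ at the node of type $2$. By Lemma~\ref{lem:weight}, $16=5a_2-a_4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
The solutions of \eqref{eq:system} are
\begin{equation}\label{eq:line}
(a_1,a_2,a_3,a_4)=(15,5,10,9)+\tau\,(2,-1,1,-5).
\end{equation}
We first show that every rational $\tau$ occurs.

\begin{proof}[Proof of Theorem~\ref{thm:CM}]
Apply Proposition~\ref{prop:orders} to the sections $\Delta_0$ and $u\Delta_0$ from Corollary~\ref{cor:section}. We find that the orders of $u$ along the $\Sigma_i$ are $\kappa(2,-1,1,-5)$ for some $\kappa$. If $\kappa=0$, then by Theorem~\ref{thm:KLPZ} the function $u$ has no pole along any divisor of the normal stack $\cF^{ss}$. It is then regular, and hence constant, since $\cF^{ss}$ is irreducible and has a proper good moduli space. This is a contradiction, because $\cV\cap\cF^{ss}$ is dense in $\cV$.

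So $\kappa\neq0$. Multiplying $\Delta_0$ by a rational power of $u$, we obtain for each $\tau\in\QQ$ a section $\Delta^\tau$, nowhere vanishing on $\cV$, with the orders \eqref{eq:line}. By Theorem~\ref{thm:KLPZ}, the divisors of $\Delta^0$ and $u$ on $\cF^{ss}$ give the two relations.
\end{proof}

To pass from $\cF^{ss}$ to $\cF$ we use the principle that a K-semistable limit minimizes the CM degree. This is known (see \cite{BX,Hat} and the references there), but we include a proof of the version we need, using the method of Blum-Xu~\cite{BX}.

\begin{lem}\label{lem:min}
Let $\cX$ and $\cX'$ be $\QQ$-Gorenstein families of klt Fano threefolds over a smooth pointed curve $(C,0)$, identified over $C\setminus0$. Let $\Delta$ be a non-zero rational section of their common CM line bundle over $C\setminus0$. If the fiber $X_0'$ is K-semistable, then the orders of $\Delta$ at $0$ satisfy $\ord_\cX\Delta\geqslant\ord_{\cX'}\Delta$.
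\end{lem}
\begin{proof}
We work over $\cO_{C,0}$, with parameter $t$. For divisible $m$, the sections of $-mK_{\cX/C}$ and $-mK_{\cX'/C}$ form two lattices of the same rank $r_m$ in the sections on the generic fiber. Choose a basis $s_j$ of the second lattice such that $t^{-e_j}s_j$ is a basis of the first, for some integers $e_j$. By \eqref{eq:KM},
\[ \ord_\cX\Delta-\ord_{\cX'}\Delta=-24\lim_{m\to\infty}\frac1{m^4}\sum_je_j. \]

The divisor $D_m=\frac1{mr_m}\sum_j\{s_j=0\}$ on $\cX'$ restricts to a divisor of basis type on $X_0'$. By Fujita-Odaka~\cite{FO} and Blum-Jonsson~\cite{BJ}, there are numbers $\delta_m$ converging to $\delta(X_0')\geqslant1$ such that $(X_0',\delta_mD_m|_{X_0'})$ is log canonical. By inversion of adjunction, so is $(\cX',X_0'+\delta_mD_m)$.

Let $v=\ord_{X_0}$, and let $A\geqslant0$ be its log discrepancy with respect to $(\cX',X_0')$. Since $v(t)=1$, this is also the discrepancy of $X_0$ over $\cX'$. So $s_j$, as a section of $-mK_{\cX'/C}$, has $v(s_j)=e_j+mA$. Log canonicity gives
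\[ A\geqslant\delta_m\,v(D_m)=\delta_m\Big(\frac1{mr_m}\sum_je_j+A\Big). \]
Hence $\limsup\frac1{mr_m}\sum_je_j\leqslant0$. Since $r_m$ grows like $m^3$, the result follows.
\end{proof}

\begin{prop}\label{prop:regular}
If the numbers \eqref{eq:line} are non-negative, then $\Delta^\tau$ is regular on all of $\cF$. In this case every smooth or nodal $V_{22}$ at which $\Delta^\tau$ is non-zero is K-semistable.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:KLPZ} and normality, $\Delta^\tau$ is regular on $\cF^{ss}$. Suppose that it has a pole along a divisor of $\cF$. In a smooth chart, take a general curve through a general point of this divisor. We get a family $\cX\to(C,0)$ with $\ord_\cX\Delta^\tau<0$, which we can assume lies in the dense open substack $\cV\cap\cF^{ss}$ away from $0$. By the properness of K-moduli, after a finite base change there is another family $\cX'$, which agrees with $\cX$ away from $0$ and has K-semistable special fiber. Since $C$ is normal, this family defines a map $C\to\cF^{ss}$, and so $\ord_{\cX'}\Delta^\tau\geqslant0$. This contradicts Lemma~\ref{lem:min}. By normality $\Delta^\tau$ is regular on $\cF$.

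Now let $X$ be a smooth or nodal $V_{22}$ with $\Delta^\tau(X)\neq0$, and let $\cX\to\mathbf A^1$ be a special test-configuration for $X$. It defines a map from $\mathbf A^1$ to the closure of $\cV$. This closure is smooth at $X$, so the map lifts to $\cF$. Let $\overline\cX\to\PP^1$ be the usual compactification, which is a trivial family away from $0$. The section $\Delta^\tau$ is constant and non-zero in this trivialization. Therefore
\begin{equation}\label{eq:Fut}
\ord_\cX\Delta^\tau=\deg\lambda=-K_{\overline\cX/\PP^1}^4=88\,\Fut(\cX),
\end{equation}
where the last equality is the intersection formula for the Futaki invariant of a special test-configuration \cite{LX}. So $\Fut(\cX)\geqslant0$. By Li-Xu~\cite{LX} it is enough to consider special test-configurations, and $X$ is K-semistable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use $\Delta=\Delta^0$, whose orders $(15,5,10,9)$ are all positive. It does not vanish on $\cV$, so by Proposition~\ref{prop:regular} every $V_{22}$ is K-semistable.

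Next we check that the zero set of $\Delta$ in $\cF^{ss}$ is the whole complement of $\cV$. Let $T\to\cF^{ss}$ be a smooth chart with $T$ affine, and let $T^\circ$ be the preimage of $\cV$. By Proposition~\ref{prop:nets} and the fact that the diagonal is affine, $T\times_\cF G^\circ$ is affine. It is a $PGL(W)$-torsor over $T^\circ$, so $T^\circ$ is affine too. Hence $T\setminus T^\circ$ has pure codimension one. By Theorem~\ref{thm:KLPZ} each of its components lies over some $\Sigma_i$, and $\Delta$ vanishes there.

Let $\cX$ be a special test-configuration for $M$ with $\Fut(\cX)=0$. Its central fiber $X_0$ is K-semistable, by Li-Wang-Xu~\cite[Lemma 3.1]{LWX}. By \eqref{eq:Fut}, $\Delta$ does not vanish at the corresponding point of $\cF^{ss}$. So $X_0$ is a smooth $V_{22}$. This proves (1).

For (2), recall that $M$ admits a K\"ahler-Einstein metric if and only if it is K-polystable \cite{Ber16,CDS}. Since $G^\circ$ is the complement of the zero set of an invariant section, $N$ is polystable if and only if its orbit is closed in $G^\circ$.

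Suppose that the orbit is closed, and let $\cX$ be a special test-configuration with $\Fut(\cX)=0$. By (1) we have $X_0=M_{N_0}$, for some $N_0\in G^\circ$ in the closure of the orbit of $N$. Thus $X_0\cong M$, which means that $\cX$ is a product. By \cite{LX}, $M$ is K-polystable.

Suppose that the orbit is not closed. By the Hilbert-Mumford criterion on the affine variety $G^\circ$, there is a one-parameter subgroup taking $N$ to a limit $N_0\in G^\circ$ outside the orbit. This gives a test-configuration with smooth central fiber $M_{N_0}\not\cong M$. Its Futaki invariant is zero by \eqref{eq:Fut}, since $\Delta(M_{N_0})\neq0$. So $M$ is not K-polystable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
By Li~\cite{Li17}, K-semistability implies that the Mabuchi functional of $M$ is bounded below, and that $R(M)=1$. By Li-Sun~\cite{LS}, if the Mabuchi functional is bounded below and $D\in|-K_M|$ is smooth, then \eqref{eq:cone} can be solved for every $\beta\in(0,1)$.
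\end{proof}

\section{Further consequences}\label{sec:further}
The numbers \eqref{eq:line} are non-negative for $-15/2\leqslant\tau\leqslant9/5$. The two ends of this interval give information about singular threefolds.

\begin{thm}
A nodal $V_{22}$ is K-semistable if all of its nodes have type $1$, or if all of its nodes have type $4$.
\end{thm}
\begin{proof}
For $\tau=-15/2$ the orders are $(0,\frac{25}2,\frac52,\frac{93}2)$, so $\Delta^\tau$ does not vanish at a threefold whose nodes all have type $1$. For $\tau=9/5$ they are $(\frac{93}5,\frac{16}5,\frac{59}5,0)$, and the same holds for type $4$. In both cases Proposition~\ref{prop:regular} applies.
\end{proof}

Some condition on the nodes is necessary, since the three examples in Section~\ref{sec:nodal} have non-zero Futaki invariant.

\begin{rem}
There is a numerical check on \eqref{eq:system}, which plays no role in the proof. Take a general line in $G$, and let $\eta$ be the class of a point on it. The total space of the corresponding family is the zero locus of a section of $(\Lambda^2\mathcal U^*)^{2}\oplus\Lambda^2\mathcal U^*(\eta)$ on $\mathrm{Gr}(3,W)\times\PP^1$. Its relative anticanonical class is $H-3\eta$, where $H$ is the Pl\"ucker class. Schubert calculus gives $H^4=89$ on it, so $\deg\lambda=12\cdot22-89=175$. The line meets $\{\mathrm{Ch}=0\}$ and $\{\det\Phi=0\}$ in $14$ and $7$ points, and indeed $14a_2+7a_1=175$ for every $\tau$. This is what one should get if the general members of these two divisors have a single node, of type $2$ and type $1$ respectively.
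\end{rem}

Finally we return to the solutions of \eqref{eq:cone} on a smooth $M_N$. By Chen-Donaldson-Sun~\cite{CDS}, any Gromov-Hausdorff limit of these metrics as $\beta\to1$ is a K\"ahler-Einstein $\QQ$-Fano variety, which is the central fiber of a special test-configuration for $M_N$. Its Futaki invariant vanishes, so by Theorem~\ref{thm:main} the limit is the smooth threefold $M_{N_0}$, where $N_0$ lies in the unique closed orbit in the closure of the orbit of $N$ in $G^\circ$. Thus on a $V_{22}$ the cone angle can always be opened up to $2\pi$, and the limit never has singularities. The only way for the continuity method to fail is through a jump of the complex structure to another smooth $V_{22}$, as happens in Tian's examples.

\begin{thebibliography}{99}
\bibitem{AZ} H. Abban and Z. Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023).
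\bibitem{ACC} C. Araujo, A.-M. Castravet, I. Cheltsov, K. Fujita, A.-S. Kaloghiros, J. Martinez-Garcia, C. Shramov, H. S\"u\ss{} and N. Viswanathan, \emph{The Calabi problem for Fano threefolds}, Cambridge Univ. Press, 2023.
\bibitem{BKM1} A. Bayer, A. Kuznetsov and E. Macr\`\i, \emph{Mukai bundles on Fano threefolds}, preprint, 2024.
\bibitem{BKM2} A. Bayer, A. Kuznetsov and E. Macr\`\i, \emph{Mukai models of Fano varieties}, preprint, 2025.
\bibitem{Ber16} R. Berman, \emph{K-polystability of $\QQ$-Fano varieties admitting K\"ahler-Einstein metrics}, Invent. Math. \textbf{203} (2016).
\bibitem{BHLLX} H. Blum, D. Halpern-Leistner, Y. Liu and C. Xu, \emph{On properness of K-moduli spaces and optimal degenerations of Fano varieties}, Selecta Math. \textbf{27} (2021).
\bibitem{BJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).
\bibitem{BX} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).
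\bibitem{CS} I. Cheltsov and C. Shramov, \emph{K\"ahler-Einstein Fano threefolds of degree 22}, arXiv:1803.02774.
\bibitem{CDS} X. Chen, S. Donaldson and S. Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. \textbf{28} (2015).
\bibitem{Don08} S. Donaldson, \emph{K\"ahler geometry on toric manifolds, and some other manifolds with large symmetry}, Handbook of geometric analysis, No. 1, Int. Press, 2008.
\bibitem{Don12} S. Donaldson, \emph{K\"ahler metrics with cone singularities along a divisor}, Essays in mathematics and its applications, Springer, 2012.
\bibitem{Fuj} K. Fujita, \emph{On Fano threefolds of degree 22 after Cheltsov and Shramov}, preprint, 2021.
\bibitem{FO} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).
\bibitem{Hat} M. Hattori, \emph{Minimizing CM degree and specially K-stable varieties}, Int. Math. Res. Not. (2024).
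\bibitem{JR} P. Jahnke and I. Radloff, \emph{Terminal Fano threefolds and their smoothings}, Math. Z. \textbf{269} (2011).
\bibitem{JP} D. Jeong and J. Park, \emph{Conical K\"ahler-Einstein metrics on K-unstable del Pezzo surfaces}, arXiv:2509.08627.
\bibitem{KLPZ} A.-S. Kaloghiros, Y. Liu, A. Petracci and J. Zhao, \emph{The boundary of K-moduli of prime Fano threefolds of genus twelve}, arXiv:2603.29827.
\bibitem{KP} A. Kuznetsov and Yu. Prokhorov, \emph{One-nodal Fano threefolds with Picard number one}, preprint, 2023.
\bibitem{Li17} C. Li, \emph{Yau-Tian-Donaldson correspondence for K-semistable Fano manifolds}, J. Reine Angew. Math. \textbf{733} (2017).
\bibitem{LS} C. Li and S. Sun, \emph{Conical K\"ahler-Einstein metrics revisited}, Comm. Math. Phys. \textbf{331} (2014).
\bibitem{LWX} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).
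\bibitem{LX} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).
\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).
\bibitem{MM} T. Mabuchi and S. Mukai, \emph{Stability and Einstein-K\"ahler metric of a quartic del Pezzo surface}, Einstein metrics and Yang-Mills connections, Dekker, 1993.
\bibitem{Muk} S. Mukai, \emph{Fano 3-folds}, Complex projective geometry, London Math. Soc. Lecture Note Ser. 179, 1992.
\bibitem{Nam} Y. Namikawa, \emph{Smoothing Fano 3-folds}, J. Algebraic Geom. \textbf{6} (1997).
\bibitem{OSS} Y. Odaka, C. Spotti and S. Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler-Einstein metrics}, J. Differential Geom. \textbf{102} (2016).
\bibitem{Pro} Yu. Prokhorov, \emph{Singular Fano threefolds of genus 12}, Sb. Math. \textbf{207} (2016).
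\bibitem{Sz10} G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and K-polystability}, Amer. J. Math. \textbf{132} (2010).
\bibitem{Sz12} G. Sz\'ekelyhidi, \emph{A remark on conical K\"ahler-Einstein metrics}, Math. Res. Lett. \textbf{20} (2013).
\bibitem{Tian97} G. Tian, \emph{K\"ahler-Einstein metrics with positive scalar curvature}, Invent. Math. \textbf{130} (1997).
\bibitem{Xu} C. Xu, \emph{K-stability of Fano varieties}, New Math. Monographs 50, Cambridge Univ. Press, 2025.
\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.
\end{thebibliography}

\end{document}
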